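\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}
\def\PROOF{\noindent{\em Proof}\,: }
\def\QED{~\hfill~$\diamond$\vspace{5mm}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\K{{\bf K}}
\def\CP{{\bf CP}}
\def\M{{\cal M}}
\def\Ham{\mathop{\rm Ham}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}

\title{Quasi-flats of every dimension in the Hamiltonian groups of complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 2$ we show that $\Ham(\CP^n)$ with Hofer's metric contains quasi-flats of all dimensions, and that it carries infinitely many linearly independent Lipschitz quasimorphisms. The proof combines circle reductions with disc potentials in positive characteristic.
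\end{abstract}

\section{\em Introduction}

The {\em Hofer norm} of a Hamiltonian diffeomorphism of a closed symplectic manifold $X$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over the Hamiltonians which generate it. It defines a bi-invariant metric $d$ on the group $\Ham(X)$. A {\em quasi-flat} of dimension $N$ is a quasi-isometric embedding of $\R^N$ into this group. Kapovich and Polterovich asked whether $\Ham(S^2)$ is quasi-isometric to a line (see the list of problems in \cite{MS}). Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CHS}, and independently Polterovich and Shelukhin \cite{PoSh}, showed that it contains quasi-flats of all dimensions. Their arguments are special to surfaces and to certain products. In higher dimensions large flats have been obtained from non-constant Hamiltonians without non-constant contractible closed orbits \cite{Us} and from continuous families of non-displaceable tori \cite{FOOO}. Neither source is available for $\CP^n$. There Entov and Polterovich constructed one Lipschitz quasimorphism \cite{EP1}. Kawamoto and Shelukhin then discovered that for $n\geq2$ the same construction gives a second one in characteristic two \cite{KS}. As far as we know, no quasi-flat of dimension greater than two has been found in $\Ham(\CP^n)$.

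We prove that there are quasi-flats of all dimensions for every $n\geq 2$. They are detected by the Entov--Polterovich quasimorphisms in infinitely many different characteristics, which turn out to be linearly independent. For $n\geq 3N-1$ we also find a bi-Lipschitz {\em subgroup} $\R^N$. We do not know whether subgroups of arbitrary rank exist for fixed $n$.

To pass from $\CP^2$ to $\CP^n$ we use the principle behind the submersion method of Paternain and Spatzier \cite{PS}. Invariant commuting functions descend to a Marsden--Weinstein reduction, so integrable systems and their tori can be passed through circle quotients and assembled in twisted products $A\times_{S^1}B$. In \cite{PS} this produces integrable geodesic flows on new manifolds. Here reduction carries to $\CP^n$ the tori and functions on $\CP^2$ which distinguish one prime from another.

In Section 2 we show that a monotone torus is superheavy over a field exactly when its disc potential has a critical point over that field. Sufficiency is well known. For necessity we know of no reference. Our proof uses the functor of Cho, Hong and Lau \cite{CHL}, the wrapping of cotangent fibres as in \cite{AS,Ab}, and direct limits over the Novikov ring as in \cite{Va}.

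In Section 3 we carry tori and functions from $\CP^2$ to $\CP^n$ through the reduction of $\C^3\times\C^{n-2}$. In Section 4 we examine a sequence of Vianna's tori \cite{Vi}, each obtained from the previous one through a local circle reduction. Their potentials are known from the work of Pascaleff and Tonkonog \cite{PT}. We find that they lose their critical points modulo the prime divisors of the sequence $1,1,2,9,365,\ldots$. Section 5 contains the construction of the flats.

\section{\em Superheavy tori}

Let $X=\CP^n$, $n\geq2$, with lines of area $1$, and put $a=1/(n+1)$. Let $\K$ be an algebraically closed field. We use monotone Floer theory with signs and local systems, for which we refer to \cite{Oh1,BC,Za,LZ}.

Denote by $c(H)$ the spectral invariant of the fundamental class over $\K$, normalized to be $\max H$ for $C^2$-small autonomous $H$. Set $\zeta_\K(H)=\lim c(kH)/k$. We recall three facts from \cite{EP1,EP2,EP3}.
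\begin{description}
\item[(Q1)] The functional $\zeta_\K$ is monotone and $\Ham(X)$-invariant, it is linear on Poisson-commuting functions, and $\zeta_\K(1)=1$.
\item[(Q2)] There is a constant $D$ with $c(H)\leq\zeta_\K(H)+D$ for all $H$.
\item[(Q3)] There is a homogeneous quasimorphism $\mu_\K$ on $\Ham(X)$ which is $1$-Lipschitz for $d$. Its value on the time one map of an autonomous $H$ with mean zero is $\zeta_\K(H)$.
\end{description}
These hold in every characteristic (cf.\ \cite{KS}), because the quantum cohomology of $\CP^n$ is always a graded field. The quasimorphism is first defined on the universal cover. On $\pi_1\Ham(X)$ it is the mixed action--Maslov homomorphism, which is independent of $\K$ and vanishes for $\CP^n$.

A closed set $A$ is {\em superheavy} over $\K$ if $\min_AH\leq\zeta_\K(H)\leq\max_AH$ for all $H$. If $G\geq0$ has zero set $A$, then
\begin{equation}\label{test}
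A\mbox{ is superheavy}\iff\zeta_\K(G)=0.
\end{equation}
Indeed, given $H$ and $\varepsilon>0$, we have $H\leq\max_AH+\varepsilon+CG$ for large $C$, and the same holds for $-H$.

Let $T\subset X$ be a monotone Lagrangian torus with a spin structure. Its discs of Maslov index $2$ have area $a$. The {\em potential} $W_T\in\Z[H_1(T)]$ counts the holomorphic ones through a generic point of $T$, each weighted by its boundary class. We regard $W_T$ as a function on $\Hom(H_1(T),\K^*)$, with coordinates $z_1,\ldots,z_n$. A change of spin structure only changes the signs of some coordinates. The Clifford torus has potential $z_1+\cdots+z_n+(z_1\cdots z_n)^{-1}$, with the critical point $(1,\ldots,1)$ over every field \cite{Cho}.

To study $T$ we choose two Hamiltonian images $L_0,L_1$ of the Clifford torus, in general position with respect to each other and to $T$. After a small isotopy there is a Weinstein neighbourhood $\{|p|\leq2\}\subset T^*T$, for a suitably scaled flat metric, which $L_0\cup L_1$ meets in finitely many distinct fibres.

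Let $\Lambda$ be the ring of series $\sum c_it^{\lambda_i}$ with $c_i\in\K$ and $0\leq\lambda_i\to\infty$. Let $C(H)$ be the Floer cochain complex over $\Lambda$ generated by the chords of $H$ from $L_0$ to $L_1$. In all maps below a rigid solution is weighted by $t^E$, where $E\geq0$ is its topological energy. For $H\leq H'$ there is a continuation map $C(H)\to C(H')$. The energy of a continuation solution $u$ is its geometric energy plus $\iint\partial_sH_s(u)$.

The Clifford torus has non-zero Floer cohomology, so there is a non-torsion class $e\in H^*(C(0))$. For $H\geq0$ let $v(H)$ be the supremum of all $s$ such that the image of $e$ in $H^*(C(H))$ is divisible by $t^s$ modulo torsion. This is the Lagrangian spectral invariant of $e$. The unit in the closed Floer cohomology of $-H$ has valuation $-c(H)$. Letting it act gives the module inequality \cite{LZ}, and with (Q2) we get
\begin{equation}\label{module}
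v(H)\leq v(0)+c(H)\leq v(0)+D+\zeta_\K(H).
\end{equation}

Next let $N_i$ be the Floer module of the pair $(T,L_i)$ with the universal local system on $T$. It is free over $\Lambda[H_1(T)]$ on the points of $T\cap L_i$. Disc bubbling gives $d_i^2=\pm t^a(W_T-(n+1))$, with the same sign for $i=0,1$. Hence
\[
\M=\Hom_{\Lambda[H_1(T)]}(N_0,N_1)
\]
is a complex. It has a $\Lambda$-basis $\{E_\gamma\}$, where $\gamma$ runs through the homotopy classes of paths in $T$ from $T\cap L_0$ to $T\cap L_1$.

\begin{Lemma}\label{kill}
If $W_T$ has no critical point over $\K$, then multiplication by $t^a$ on $\M$ is null-homotopic.
\end{Lemma}

\PROOF Apply $z_j\partial/\partial z_j$ to the matrix equation for $d_1^2$. This shows that $t^az_j\partial W_T/\partial z_j$ is null-homotopic on $N_1$, and therefore on $\M$. By the Nullstellensatz the functions $z_j\partial W_T/\partial z_j$ generate the unit ideal of $\K[H_1(T)]$.
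\QED

For $H\geq0$ vanishing on $T$ there is a chain map $F_H:C(H)\to\M$, the functor of \cite{CHL} on morphisms. It counts solutions of $(du-X_H\otimes\beta)^{0,1}=0$ on a disc with three boundary punctures, whose sides go to $T$, $L_0$ and $L_1$. The form $\beta$ is closed and vanishes along the last two sides. It is the standard form at the puncture between them, and it is zero near the other two punctures. No condition is needed along the first side, since $H$ and $X_H$ vanish on $T$. If $H\leq H'$ both vanish on $T$, the usual monotone interpolation shows that $F_H$ is homotopic over $\Lambda$ to the composite of continuation with $F_{H'}$.

We now fix the Hamiltonian. Take a smooth function $h$ which equals $r^2/2$ on $[0,\frac12]$ and is constant on $[1,\infty)$. We require that on $(0,1)$ the derivative $h'$ be positive and $h''$ have a single zero. Let $H=h(|p|)$, extended to $X$ by a constant. Let $k\to\infty$ along a sequence with gaps at least $1$ for which all chords of $kH$ are non-degenerate. Write $C_k=C(kH)$ and $F_k=F_{kH}$.

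All our Hamiltonians are constant on the shell $1\leq|p|\leq2$, and we use one fixed almost complex structure there. The monotonicity lemma gives a $\delta\in(0,\frac18]$, independent of $k$, such that
\begin{equation}\label{shell}
\mbox{a solution with $E<\delta$ lies in $\{|p|<2\}$ or misses $\{|p|\leq1\}$.}
\end{equation}
Inside $\{|p|<2\}$ everything is exact. Solutions preserve the homotopy class $\gamma$, and $E$ is the action of the output minus that of the input. A chord at radius $r$ has action $k(h(r)-rh'(r))$, and the points of $T\cap L_i$ have action $0$.

Let $\ell>0$ be the length of the geodesic in the class $\gamma$. The chords in this class correspond to the solutions of $kh'(r)=\ell$. For $k>8\ell+1$ there are two. The first, $x_k$, has $r=\ell/k$ and action $-\ell^2/2k$. The second, $y_k$, has $\frac12<r<1$ and action $kh(r)-r\ell\geq\frac18$. The derivative of the latter action with respect to $k$ is $h(r)\geq\frac18$.

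\begin{Lemma}\label{triangle}
For fixed $\gamma$ and large $k$ we have $F_k(x_k)=\pm t^{\ell^2/2k}E_\gamma$ modulo $t^\delta$.
\end{Lemma}

\PROOF By (\ref{shell}) the count may be made in $T^*T$, and then in its cover $T^*\R^n$. The boundary conditions there are the zero section and the fibres over two points $q_0,q_1$ at distance $\ell$. Every solution has energy $\ell^2/2k$.

Replace $h(r)$ by $s^2h(r/s)$ and let $s$ increase from $1$. The chord $x_k$ does not change. The only other chord has action at least $ks^2/8-s\ell>0$, so it cannot be the input of a solution. The zero section meets each fibre once, so no strip can break off at the other two punctures. There is no bubbling, and the Hamiltonian is constant at infinity. Thus the signed count depends neither on $s$ nor on the almost complex structure, taken standard at infinity.

Since $\beta$ is exact, a gauge transformation turns the solutions into holomorphic triangles. We arrange that they are holomorphic for the standard complex structure. In the region $|p|\leq s/2$ their sides lie on the affine planes
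\[
p=0,\qquad q=q_0,\qquad q+kp=q_1 .
\]
Their area is fixed, so by monotonicity they stay in this region when $s$ is large. Choose orthonormal coordinates in which no component of $q_1-q_0$ vanishes. The problem is then a product of $n$ problems in $\C$, each for a non-degenerate Euclidean triangle of positive area. By the Riemann mapping theorem each has exactly one solution, and this solution is regular.
\QED

Call a map of $\Lambda$-modules an {\em almost isomorphism} if its kernel and cokernel are killed by $t^\varepsilon$ for every $\varepsilon>0$.

\begin{Lemma}\label{limit}
For every positive multiple $A$ of $\delta$, the maps $F_k$ induce an almost isomorphism
\[
\varinjlim_k H^*(C_k/t^A)\longrightarrow H^*(\M/t^A).
\]
\end{Lemma}

\PROOF First let $A=\delta$. By (\ref{shell}) the complex $C_k/t^\delta$ is the direct sum of an exterior part and of one part for each class $\gamma$. The continuation maps respect this splitting. They vanish on the exterior part, where $\iint\partial_sH_s\geq h(1)\geq\delta$. The differential of $\M/t^\delta$ is zero, since a strip for $(T,L_i)$ inside $\{|p|<2\}$ has zero energy.

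Fix $\gamma$ and take $k$ large. The values of the actions show that, modulo $t^\delta$, the differential vanishes on $x_k$ and $y_k$, continuation kills $y_k$, and continuation sends $x_k$ to a multiple of $x_{k'}$. By Lemma \ref{triangle} and the compatibility of $F_k$ with continuation, this multiple is $\pm t^{\ell^2/2k-\ell^2/2k'}x_{k'}$ when $k$ is large. Let $I\subset\Lambda$ be the maximal ideal. Since $\ell^2/2k\to0$, the $\gamma$-part of the limit is $I/t^\delta I$, and it maps to $(\Lambda/t^\delta)E_\gamma$ in the natural way. This is an almost isomorphism.

For general $A$ use induction and the exact sequences
\[
0\to C/t^A\stackrel{t^\delta}{\longrightarrow}C/t^{A+\delta}\to C/t^\delta\to0
\]
for $C=C_k$ and $C=\M$. Direct limits are exact. Since $I^2=I$, the modules killed by $I$ are closed under extensions, so the five lemma holds for almost isomorphisms.
\QED

\begin{Proposition}\label{criterion}
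A monotone torus $T\subset\CP^n$ is superheavy over $\K$ if and only if $W_T$ has a critical point over $\K$.
\end{Proposition}

\PROOF A critical point is a local system for which $T$ has non-zero Floer cohomology \cite{BC}. Then $T$ is heavy, and hence superheavy by (Q1); see \cite{EP3,LZ}.

Suppose there is no critical point, and let $e_k\in H^*(C_k)$ be the image of $e$. Fix a multiple $A>a+1$ of $\delta$. By Lemma \ref{kill}, $F_k(t^ae_k)$ vanishes in $H^*(\M/t^A)$. By Lemma \ref{limit}, $t^{a+1}e_k$ vanishes in $H^*(C_k/t^A)$ for large $k$. This means that $t^{a+1}e_k$ is divisible by $t^A$, so $v(kH)\geq A-a-1$. As $A$ is arbitrary, $v(kH)$ is unbounded. Now (\ref{module}) forces $\zeta_\K(H)>0$, although $H$ vanishes on $T$.
\QED

\begin{Example}{\rm
Let $\Phi$ be the moment map of $SO(3)$ on $\CP^2$. Thimm's method \cite{Th} for the chain $SO(2)\subset SO(3)$ gives the commuting functions $|\Phi|^2$ and $\Phi_3$. One of their fibres is ${\bf RP}^2$, and another is the Chekanov torus \cite{Wu,OU}. The potential of the latter has critical points in characteristic $0$ and none in characteristic $2$. So the superheavy fibre of this integrable system depends on the field. This is the phenomenon used in \cite{KS}.}
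\end{Example}

\section{\em Reduced spaces}

We view $\CP^n$ as the reduction of $\C^3\times\C^{n-2}$ by the diagonal circle at the level $\pi|w|^2=1$. Invariant functions induce functions on $\CP^n$, and commuting functions induce commuting ones \cite[Lemma 3.4]{PS}. In this section $\CP^2$ is the reduction of $\C^3$ at the level $3a$.

Let $T\subset\CP^2$ be a monotone torus. After a small Hamiltonian isotopy, its discs of Maslov index $2$, which have the least possible area, are regular for the standard complex structure \cite{Oh2}. Let $\tilde T\subset\C^3$ be the preimage of $T$, and let $S\subset\C$ be the circle of area $a$ about the origin. In analogy with the twisted products of \cite[Proposition 4.2]{PS} we put
\[
\hat T=\tilde T\times_{S^1}S^{n-2}\subset\CP^n ,
\]
where $S^{n-2}=S\times\cdots\times S$. Such lifts have also been studied in \cite{CHW}. Projection identifies $H_1(\tilde T)=\pi_2(\C^3,\tilde T)$ with $\pi_2(\CP^2,T)$ and preserves areas and Maslov indices. The same is true in $\C^{n+1}$. Hence $\hat T$ is a monotone torus.

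\begin{Lemma}\label{lift}
Suppose that $\K$ does not have characteristic $3$ and that $0$ is not a critical value of $W_T$. Then $W_{\hat T}$ has a critical point over $\K$ if and only if $W_T$ has one.
\end{Lemma}

\PROOF We may assume $n\geq3$. Consider a Lagrangian $Q$ in a projective space and its preimage $\tilde Q$ in the sphere. A holomorphic disc with boundary on $Q$ has a holomorphic lift which avoids the origin. Multiplying by the exponential of a holomorphic function, we can put the boundary of the lift on $\tilde Q$. The lift is then unique up to the circle action. Conversely, a disc on $\tilde Q$ through the origin is divisible by a Blaschke factor, so its area is at least that of a line.

Thus the discs of Maslov index $2$ through corresponding points of $Q$ and $\tilde Q$ are in bijection. Their linearized problems differ by the trivial problem $(\C,\R)$. Hence regularity is preserved, and so are the signs, up to the choice of spin structure and a common sign.

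Apply this to $T$ and to $\hat T$. A disc of Maslov index $2$ on $\tilde T\times S^{n-2}$ is non-constant in exactly one factor, and each circle $S$ bounds one such disc through a given point. So $W_{\hat T}$ is the restriction of $W_{\tilde T}+y_1+\cdots+y_{n-2}$ to the local systems with holonomy $\pm1$ along the diagonal circle, the sign depending on the spin structures.

Every local system on $\tilde T$ has the form $b\mapsto\tau^{m(b)/2}\rho(b)$, where $m$ is the Maslov class, $\tau\in\K^*$, and $\rho$ is a local system on $T$. The Hopf circle has $m/2=3$, so $(\tau,\rho)$ parametrizes an unramified triple cover. On this cover
\[
W_{\hat T}=\tau W_T(\rho)+y_1+\cdots+y_{n-2},\qquad \tau^3y_1\cdots y_{n-2}=\pm1 .
\]
At a critical point $\rho$ must be critical for $W_T$. Conversely, let $\rho$ be critical and write $W_T(\rho)=3\lambda\neq0$. Then $y_j=\tau\lambda$ with $\tau^{n+1}\lambda^{n-2}=\pm1$ is a critical point.
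\QED

Choose a smooth circle-invariant function $f\geq0$ on $\C^3$ whose zero set is $\tilde T$. Regard it as a function of three of the coordinates of $\C^{n+1}$, and let $f'$ be the induced function on $\CP^n$. By (Q1), $\zeta_\K(f')$ does not depend on which three coordinates are used.

\begin{Proposition}\label{descend}
Under the hypotheses of Lemma \ref{lift}, $\zeta_\K(f')=0$ if $W_T$ has a critical point over $\K$, and $\zeta_\K(f')>0$ otherwise.
\end{Proposition}

\PROOF In the first case $\hat T$ is superheavy by Lemma \ref{lift} and Proposition \ref{criterion}, and $f'$ vanishes on it.

In the second case $\hat T$ is not superheavy. For each of the other $n-2$ coordinates put $g_j=(\pi|w_j|^2-a)^2$. The functions $f,g_1,\ldots,g_{n-2}$ are invariant and commute on $\C^{n+1}$, so the induced functions commute on $\CP^n$. Their sum has zero set $\hat T$. By (\ref{test}) and (Q1),
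\[
\zeta_\K(f')+\sum_j\zeta_\K(g_j')>0 .
\]
Each $g_j'$ vanishes on the Clifford torus, which is superheavy over every field. Hence $\zeta_\K(g_j')=0$.
\QED

\section{\em Examples in the projective plane}

The circle acts on $\{w_1w_2\neq1\}\subset\C^2$ with weights $(1,-1)$, and $w_1w_2$ is a coordinate on the reduced space at level zero. An embedded loop around the puncture which misses the origin lifts to a Lagrangian torus. There are two kinds of such loops, according as they enclose the origin or not \cite{Au}. If a torus lies in a region modelled on this space, {\em mutation} replaces its loop by a loop of the other kind.

Starting with the Clifford torus in $\CP^2$, this operation can be repeated indefinitely, and the potentials change by the algebraic mutations of Galkin and Usnich \cite{GU}. This is proved in \cite[Section 4]{PT}, and the resulting tori are those of \cite{Vi}. We need only the branch obtained by alternating two of the three initial directions. To state the result for this branch, define rational functions $x_k$ of $x_1,x_2$ by
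\begin{equation}\label{rec}
x_{k-1}x_{k+1}=1+x_k^3,\qquad\mbox{and put}\qquad W=\frac{1+x_1^3+x_2^3}{x_1x_2}.
\end{equation}
The substitution $(x_1,x_2)\mapsto(\omega x_1,\omega^{-1}x_2)$, with $\omega^3=1$, fixes $W$ and multiplies each $x_k$ by $\omega^{\pm1}$.

\begin{Proposition}[\cite{PT,Vi}]\label{tori}
For each $k\geq1$ there is a monotone torus $T_k\subset\CP^2$ with the following property. The group $H_1(T_k)$ is identified with the index three lattice of invariant monomials in $x_k,x_{k+1}$, and $W_{T_k}$ is the function $W$ written in these two variables.
\end{Proposition}

Thus $T_1$ is the Clifford torus, in the variables $x_1^2/x_2$ and $x_2^2/x_1$. The next one is the Chekanov torus, with $W=x_3/x_2+(1+x_2^3)^2/(x_2x_3^2)$.

Let $u_k$ be the value of $x_k$ at $x_1=x_2=1$. This sequence begins $1,1,2,9,365$.

\begin{Lemma}\label{critical}
The $u_k$ are integers. If $\K$ does not have characteristic $3$, then $W_{T_k}$ has a critical point over $\K$ if and only if $u_ku_{k+1}\neq0$ in $\K$. Its critical values are non-zero.
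\end{Lemma}

\PROOF Let $Y$ be the affine surface over $\Z$ with coordinates $x_0,\ldots,x_3$ and equations
\[
x_0x_2=1+x_1^3,\qquad x_1x_3=1+x_2^3 .
\]
Its coordinate ring is a cluster algebra of rank two \cite{FZ}. The polynomial
\[
x_4=x_0x_3^3-3x_2^2-3x_2^5-x_2^8
\]
satisfies $x_2x_4=1+x_3^3$ on $Y$, and there is a symmetric formula for $x_{-1}$. So the shift of indices is an automorphism of $Y$ over $\Z$. It follows that every $x_k$ is a regular function on $Y$, and that $U_k=\{x_kx_{k+1}\neq0\}$ is an open algebraic torus with coordinates $x_k,x_{k+1}$. Evaluating at $(2,1,1,2)$ shows that $u_k\in\Z$.

The function $W=x_0x_3-x_1^2x_2^2$ is regular on $Y$. By Proposition \ref{tori}, its restriction to $U_k$ is the pullback of $W_{T_k}$ under a triple cover, which is unramified over $\K$. So it suffices to locate the critical points of $W$ on $Y$.

The set $x_1=0$ is a union of lines. On each of them $x_0$ is a non-zero constant and $x_3$ is free, so $W=x_0x_3$ has no critical point there. The same holds for $x_2=0$. On $U_1$ the equations are
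\[
2x_1^3-x_2^3=1=2x_2^3-x_1^3 ,
\]
which give $x_1^3=x_2^3=1$. Hence there are nine critical points, and $W=3/(x_1x_2)\neq0$ at each of them. Multiplying $x_1$ and $x_2$ by cube roots of unity preserves (\ref{rec}) and multiplies each $x_k$ by a cube root of unity. Therefore $x_k^3=u_k^3$ at all nine points. They lie in $U_k$ exactly when $u_ku_{k+1}\neq0$.
\QED

\begin{Lemma}\label{primes}
There are primes $p_1,p_2,\ldots$ different from $3$, and indices $3\leq k_1<k_2<\cdots$, such that $u_{k_i}$ is the first term of $u_1,u_2,\ldots$ divisible by $p_i$.
\end{Lemma}

\PROOF The sequence increases strictly from $u_2$ on, and $u_k^3$ and $u_{k-1}u_{k+1}$ are consecutive integers. By St\o rmer's theorem \cite{St}, only finitely many pairs of consecutive integers have all their prime factors in a given finite set. Hence infinitely many primes divide some $u_k$. Each term has finitely many prime factors, so the indices of first appearance are unbounded.
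\QED

For instance one may begin with $p_1=2$, $k_1=3$ and $p_2=5$, $k_2=5$.

\section{\em Flats}

Write $\zeta_0,\mu_0$ for the invariants over $\C$, and $\zeta_j,\mu_j$ for those over the algebraic closure of the field with $p_j$ elements.

\begin{Theorem}
Let $n\geq2$.

{\bf a)} The homogeneous quasimorphisms $\nu_j=\mu_j-\mu_0$, $j\geq1$, on $\Ham(\CP^n)$ are Lipschitz for Hofer's metric and linearly independent.

{\bf b)} For every $N$ there is a quasi-isometric embedding $\R^N\to(\Ham(\CP^n),d)$.

{\bf c)} If $n\geq3N-1$, there is a bi-Lipschitz embedding $\R^N\to(\Ham(\CP^n),d)$ which is a group homomorphism.
\end{Theorem}

\PROOF Let $f_i'$ be the function on $\CP^n$ which Section 3 associates with the torus $T_{k_i-1}$, and let $\varphi_i^s$ be its flow. The product $u_{k_i-1}u_{k_i}$ is non-zero, divisible by $p_i$, and prime to $p_j$ for $j>i$. So Lemma \ref{critical} and Proposition \ref{descend} give
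\[
\zeta_0(f_i')=0,\qquad\zeta_i(f_i')>0,\qquad\zeta_j(f_i')=0\quad(j>i).
\]
By (Q1) and (Q3) we have $\nu_j(\varphi_i^s)=B_{ji}\,s$, where $B_{ji}=\zeta_j(f_i')-\zeta_0(f_i')$. For every $N$ the matrix $B=(B_{ji})_{i,j\leq N}$ is triangular with positive diagonal, and hence invertible. Each $\nu_j$ is $2$-Lipschitz by (Q3). This proves {\bf a)}.

For $s\in\R^N$ put $\Psi(s)=\varphi_1^{s_1}\cdots\varphi_N^{s_N}$. Since $d$ is bi-invariant,
\[
d(\Psi(s),\Psi(s'))\leq\sum_i|s_i-s_i'|\,\max f_i' .
\]
Since the $\nu_j$ are quasimorphisms, there is a constant $C$ with $|\nu_j(\Psi(s))-(Bs)_j|\leq C$ for all $s$ and all $j\leq N$. Therefore
\[
d(\Psi(s),\Psi(s'))\geq{\textstyle\frac12}\,\|B(s-s')\|_\infty-C .
\]
As $B$ is invertible, {\bf b)} follows.

If $n+1\geq3N$, place $f_1,\ldots,f_N$ on disjoint triples of coordinates of $\C^{n+1}$. These functions are invariant and commute, so $f_1',\ldots,f_N'$ commute on the reduced space $\CP^n$. Then $\Psi$ is a homomorphism, and $\Psi(s)$ is generated by $\sum s_if_i'$. By (Q1) we may take $C=0$, which proves {\bf c)}.
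\QED

\end{document}
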